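\documentclass[12pt]{amsart}
\usepackage[centering]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{savin}{Theorem (Savin)}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\title[Regularity in Alexandrov's gluing theorem]
{Regularity up to the seam in Alexandrov's gluing theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that a convex surface in $\R^3$ is intrinsically the union of two smooth pieces of positive
curvature, joined along a curve whose two geodesic curvatures have positive sum. We show that this curve is a
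smooth edge, and that both pieces are smooth up to it. This extends Pogorelov's regularity theorem to metrics
whose curvature has a singular part along a curve, and it solves the Weyl problem for surfaces with disjoint
smooth edges.
\end{abstract}

\maketitle

\section{Introduction}
\label{int}

Let $\Sigma$ be a convex surface, that is, an open part of the boundary of a convex set in $\R^3$ with interior
points. We study $\Sigma$ near a curve along which its intrinsic metric is glued from two smooth pieces. In Fermi
coordinates on a square $Q=(-\delta_0,\delta_0)^2$, such a metric takes the form
\begin{equation}\label{int.1}
g=dt^2+G(s,t)^2ds^2,\qquad G>0,\quad G(s,0)=1,
\end{equation}
where $G$ is $C^\infty$ on each of the halves $Q_\pm=Q\cap\{\pm t\geq0\}$. The geodesic curvature of $\{t=0\}$ as
the boundary of $Q_\pm$ is $k_\pm(s)=\mp G_t(s,0\pm)$. We assume that the Gauss curvature satisfies
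\begin{equation}\label{int.2}
K=-G_{tt}/G>0\quad\mbox{on $Q_+$ and on $Q_-$},
\end{equation}
and that
\begin{equation}\label{int.3}
k_++k_->0.
\end{equation}
One of $k_\pm$ may be negative, and $K$ may jump across $\{t=0\}$.

A \emph{convex realization} of $g$ is a homeomorphism $X$ of $Q$ onto a convex surface $\Sigma$ that preserves
the lengths of curves. The space curve $\gamma(s)=X(s,0)$ is its \emph{seam}. Our main result is the following.

\begin{theorem}\label{inth.1}
Let $g$ satisfy \eqref{int.1}--\eqref{int.3}, and let $X$ be any convex realization of $g$. Then
$X\in C^\infty(Q_+)\cap C^\infty(Q_-)$. In particular the seam is a $C^\infty$ curve. At each of its points the outer
normals of the two pieces make an angle $\theta\in(0,\pi)$, and its normal curvatures in the two pieces are
\begin{equation}\label{int.4}
a_\pm=\frac{k_\mp+k_\pm\cos\theta}{\sin\theta}>0.
\end{equation}
\end{theorem}

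For closed surfaces this gives an intrinsic characterization.

\begin{theorem}\label{inth.2}
Let $M$ be a sphere obtained from finitely many compact smooth Riemannian surfaces with $K>0$ by identifying their
boundary circles isometrically in pairs. The following are equivalent.
\begin{enumerate}
\item[(i)] $k_++k_->0$ on every seam.
\item[(ii)] There is an isometry of $M$ onto a closed convex surface in $\R^3$ which is $C^\infty$ on each closed
piece and has $0<\theta<\pi$ along every seam.
\end{enumerate}
The convex surface is unique up to congruence.
\end{theorem}

\begin{remark}\label{inrk.1}
Let $M$ be the double of a disc with $K>0$ and positive geodesic curvature. By uniqueness, the involution of $M$
is induced by a reflection of $\R^3$, so the seam is planar. In this symmetric case we recover the existence of a
convex cap that is smooth up to its boundary; see Delano\"e \cite{De} and Hong \cite{Ho}.
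\end{remark}

Weyl's problem for smooth metrics of positive curvature on the sphere was solved by Nirenberg \cite{Ni}, and by
Alexandrov \cite{Al} and Pogorelov \cite{Po}. The second solution consists of an existence theorem for general convex
metrics and a local regularity theorem for smooth ones. Its existence part covers glued metrics: by Alexandrov's
gluing theorem, $M$ is isometric to a closed convex surface whenever $k_++k_-\geq0$. Its regularity part applies
only away from the seams. The later results for metrics of low regularity \cite{He,NS} and for $K\geq0$
\cite{GL,HZ} require the curvature to be a bounded function, whereas here it is the measure
$K\,dA+(k_++k_-)\,ds$. Boundary regularity is known when the boundary is constrained to lie on a given surface,
such as a plane \cite{De,Ho} or, under further hypotheses, a sphere \cite{Ko}. Surfaces glued from flat pieces were
studied by Demaine and Price \cite{DP}, who take piecewise $C^2$ regularity as a hypothesis. To our knowledge,
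regularity at the seam between two unrelated positively curved pieces has remained open. We do not treat points
where $k_++k_-=0$. By Theorem \ref{inth.2}, a seam containing such a point cannot be a smooth edge with $\theta>0$.

The difficulty is that the seam is an unknown space curve. Each piece solves a Monge--Amp\`ere equation whose
Dirichlet data are given by $\gamma$, while $\gamma''$ is determined by the normal derivatives of both solutions.
This system degenerates if $\theta$ or $a_\pm$ vanishes. We show that a partial Legendre transform, a classical
device in two dimensions \cite{Sc}, turns each piece into a solution of an obstacle problem. The free boundary of
that problem is the graph of the normal derivative along the seam. We estimate the free boundary first, and then
apply the boundary Schauder theory of Savin \cite{Sa}.

In Section \ref{c1} we show that the seam is $C^1$ and derive a weak form of \eqref{int.4}. In Section \ref{an}
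we prove that $\theta>0$. Section \ref{c2} contains the main estimates, which give $\gamma\in C^{2,\alpha}$. In
Section \ref{sm} we prove that $a_\pm>0$ and complete the proofs of both theorems.

\section{$C^1$ estimates}
\label{c1}

From now on $X$ is as in Theorem \ref{inth.1}. All arguments take place near an arbitrary point of the seam, which
we take to be $s=0$. The positive constants $c,C$ may depend on $X$ and on this point. We use three classical facts.
\begin{enumerate}
\item[(F1)] A convex surface whose metric is $C^\infty$ and has positive curvature is $C^\infty$
\cite[Ch.~II]{Po}. Thus $X$ is smooth where $t\neq0$.
\item[(F2)] The area of the spherical image of a Borel subset of a convex surface equals its intrinsic curvature
\cite[Ch.~V]{Al}. For the metric \eqref{int.1} the intrinsic curvature is $K\,dA+(k_++k_-)\,ds$, by the
Gauss--Bonnet formula.
\item[(F3)] If convex sets converge to a convex set with interior points, then the intrinsic distances on their
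boundaries converge locally uniformly \cite[Ch.~III]{Al}.
\end{enumerate}
Let $\cC(s)$ be the tangent cone at $\gamma(s)$ of the convex set bounded by $\Sigma$, with its apex moved to the
origin.

\begin{lemma}\label{c1lm.1}
The unit vectors $m_\pm(s)=\pm\lim_{t\to0\pm}X_t(s,t)$ exist for every $s$, and $T=\gamma'$ has locally bounded
variation. The vector measures
\[\mu_\pm=dT-k_\pm m_\pm\,ds\]
have the form $\mu_\pm=-\nu_\pm|\mu_\pm|$, where $\nu_\pm(s)$ is an outer unit normal of $\Sigma$ at $\gamma(s)$
for $|\mu_\pm|$-almost every $s$.
\end{lemma}

\begin{proof}
Let $e$ be an interior vector of $\cC(s_0)$. Every outer normal $N$ at a point near $\gamma(s_0)$ satisfies
$N\cdot e<0$. Hence $\zeta=X\cdot e$ has nonnegative Hessian with respect to $g$ near $(s_0,0)$, for $t\neq0$. In
particular
\[\zeta_{tt}\geq0,\qquad \zeta_{ss}-\frac{G_s}{G}\zeta_s+GG_t\zeta_t\geq0.\]
The first inequality, for three independent vectors $e$, shows that $m_\pm$ exist. In the second we let $t\to0\pm$.
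Since $\zeta$ is Lipschitz and $G_s(s,0)=0$, we get $e\cdot\mu_\pm\geq0$ near $s_0$ in the sense of distributions.
Therefore $\mu_\pm$ are measures. Moreover $e\cdot\nu_\pm\leq0$ holds $|\mu_\pm|$-almost everywhere on the open set
of those $s$ for which $e$ is interior to $\cC(s)$. Letting $e$ run through $\mathbb{Q}^3$ proves the last claim.
\end{proof}

By (F2), the outer normals at $\gamma(s)$ form a convex spherical set of area zero. So $\cC(s)$ is a half-space or
a dihedral wedge, and $\partial\cC(s)$ is isometric to the plane. By (F3), a subsequence of the maps
$v\mapsto r^{-1}[X((s,0)+rv)-\gamma(s)]$ converges as $r\to0$ to an isometry of the Euclidean plane onto
$\partial\cC(s)$. This isometry sends $(\pm1,0)$ to $\pm T(s\pm)$ and $(0,\pm1)$ to $m_\pm(s)$. There are two
cases. If $T(s+)=T(s-)$, then $m_\pm\perp T$, and $\partial\cC(s)$ consists of the two half-planes
$\R T+\R_+m_\pm$. Otherwise we call $s$ a \emph{corner}. Then $\cC(s)$ is a proper wedge, and $T(s+)$ and $-T(s-)$
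lie in its two different open faces.

We choose orthonormal coordinates $(x,y,z)$ with origin at $\gamma(0)$ and with the $z$-axis along the inner bisector
of $\cC(0)$. If $s=0$ is not a corner, the $x$-axis points along $T(0)$. If it is a corner, the $y$-axis is the edge of
$\cC(0)$, and the $x$-axis is oriented so that $T(0\pm)$ have positive $x$-components. For $|x|$ small and
$|y|\leq y_0$, the surface is then the graph of a convex Lipschitz function $u\geq0$ with $u(0)=0$. The seam is a
curve $(x,Y(x),Z(x))$ with $Y$ Lipschitz. We orient the $y$-axis so that $X(Q_\pm)$ lies over
$\{\pm(y-Y(x))\geq0\}$. Off the seam $u$ is smooth, and
\begin{equation}\label{c1.1}
\det D^2u=f:=K(1+|Du|^2)^2,\qquad 0<\lambda\leq f\leq\Lambda.
\end{equation}
If $v$ is a convex quadratic polynomial with $\det D^2v>\Lambda$, then $v-u$ has no local maximum off the seam. We
refer to this as the comparison principle, and we write $S_h=\{u\leq h\}$.

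\begin{lemma}\label{c1lm.2}
There are no corners. Hence $\gamma\in C^1$.
\end{lemma}

\begin{proof}
Suppose $s=0$ is a corner. Then $\cC(0)=\{z\geq\kappa|x|\}$ with $\kappa>0$, so $u\geq\kappa|x|$ and
$u(0,y)=o(|y|)$. Since $u$ is strictly convex off the seam, it vanishes only at the origin, and $S_h$ shrinks to the
origin as $h\to0$. Let
\[v=\frac{\kappa^2x^2}{4h}+\frac{2\Lambda h}{\kappa^2}y^2+hy,\qquad\det D^2v=2\Lambda.\]
In $S_h$ the first term is at most $u/4$. For small $h$ the sum of the other two terms is at most $h/2$ in $S_h$,
and at most $Ch|x|\leq u/2$ on the seam. Thus $v\leq u$ on the boundary of $S_h\cap\{y\geq Y(x)\}$, and hence in
this set. This gives $u(0,y)\geq hy$ for small $y>0$, a contradiction.
\end{proof}

Now $Y'$ and $Z'$ are continuous functions of bounded variation which vanish at $0$. Let $N_\pm(s)$ be the outer
unit normal of the face $\R T+\R_+m_\pm$, and let $\theta\in[0,\pi)$ be the angle between $N_+$ and $N_-$. Then
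\begin{equation}\label{c1.2}
m_\mp=-\cos\theta\,m_\pm-\sin\theta\,N_\pm.
\end{equation}
Let $\beta_-(x)\leq\beta_+(x)$ be the one-sided derivatives of $u(x,\cdot)$ at $y=Y(x)$. By convexity, $\beta_+$ is
upper and $\beta_-$ is lower semicontinuous. Put
\[\gamma_x=(1,Y',Z'),\qquad q(x,p)=Z'(x)-pY'(x),\qquad n(x,p)=(q,p,-1).\]
Then $n\perp T$, and the subgradients of $u$ at $(x,Y(x))$ are the pairs $(q(x,p),p)$ with
$\beta_-(x)\leq p\leq\beta_+(x)$. Since $n\times n_p=\gamma_x$, the unit vector $n/|n|$ turns about $T$ with
angular speed $|\gamma_x||n|^{-2}$ as $p$ varies. Setting
\[\Phi(x,p)=\int_0^p|\gamma_x||n(x,p')|^{-2}dp',\qquad\vp(x,p)=\Phi(x,\beta_+(x))-\Phi(x,p),\]
we have
\begin{equation}\label{c1.3}
\frac{n}{|n|}=\cos\vp\,N_+-\sin\vp\,m_+,\qquad\theta=\Phi(x,\beta_+)-\Phi(x,\beta_-).
\end{equation}
Note that $\Phi$ is a smooth function of $(Y',Z',p)$ with $\Phi_p>0$. In particular $\theta$ is upper
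semicontinuous. We regard functions on the seam as functions of $s$ or of $x$, as convenient.

\begin{lemma}\label{c1lm.3}
As measures,
\begin{equation}\label{c1.4}
dT=k_\pm m_\pm\,ds-N_\pm|\mu_\pm|,\qquad\sin\theta\,|\mu_\pm|=(k_\mp+k_\pm\cos\theta)\,ds.
\end{equation}
\end{lemma}

\begin{proof}
We compute the area of the spherical image of the part of the seam over an interval $I$. For fixed $p$, the
function $U(x)=\min_{|y|\leq y_0}(u(x,y)-py)$ is convex. It satisfies $U\leq Z-pY$, with equality on
$E_p=\{x\in I:\beta_-(x)\leq p\leq\beta_+(x)\}$. Hence $U$ is differentiable at each point of $E_p$, and
$U'=q(\cdot,p)$ there. The derivatives of two functions of bounded variation agree, as measures, on any Borel set of
common continuity points where the functions agree \cite[Propositions 3.73 and 3.92]{AFP}. So on $E_p$,
\[dU'=dZ'-p\,dY'=-n\cdot d\gamma_x=-|\gamma_x|\,n\cdot dT.\]
In the coordinates $(q,p)$ the area element of the sphere is $|n|^{-3}dq\,dp$. The slice of the spherical image at
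height $p$ is the image of $E_p$ under the monotone function $U'$. By Fubini's theorem, \eqref{c1.3} and
\eqref{c1.2}, the area is therefore
\begin{align*}
\int dp\int_{E_p}|n|^{-3}\,dU'
&=-\int_I\Big(\int_0^\theta(\cos\vp\,N_+-\sin\vp\,m_+)\,d\vp\Big)\cdot dT\\
&=\int_I(m_++m_-)\cdot dT.
\end{align*}
By (F2) it also equals $\int_I(k_++k_-)\,ds$. Thus $m_+\cdot\mu_++m_-\cdot\mu_-=0$. Both terms are nonnegative by
Lemma \ref{c1lm.1}, because $m_\pm\in\cC(s)$. So both vanish. The only outer unit normal orthogonal to $m_\pm$ is
$N_\pm$, and hence $\nu_\pm=N_\pm$. This is the first identity. For the second, take the inner product of the first
with $m_\mp$, and use \eqref{c1.2} and $m_\mp\cdot dT=k_\mp\,ds$.
\end{proof}

\section{Angle estimate}
\label{an}

By \eqref{c1.4} and \eqref{int.3}, $\theta>0$ almost everywhere. We need this at every point. The proof uses
barriers on sheared sections, in the manner of \cite{TW,Sa}.

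\begin{theorem}\label{anth.1}
The angle $\theta$ is positive at every point of the seam.
\end{theorem}

\begin{proof}
Suppose $\theta(0)=0$. Then $u$ is differentiable at the origin, and $\theta\to0$, $N_+\to(0,0,-1)$ as $s\to0$. By
\eqref{c1.4} and \eqref{int.3}, near $0$ we have $ds\leq C\theta|\mu_+|$ and $dT=((0,0,1)+o(1))|\mu_+|$. It follows
that $dZ'=(1+o(1))|\mu_+|$, that $|dY'|=o(1)\,dZ'$, and that
\begin{equation}\label{an.1}
dx\leq C(\beta_+-\beta_-)\,dZ'.
\end{equation}
In particular $Z$ is strictly convex. Put $\ep=1/10$. In a neighborhood of the origin,
\begin{equation}\label{an.2}
|Du|\leq\ep,\qquad|Y'|\leq\ep|Z'|,\qquad|Y|\leq\ep Z.
\end{equation}
Consequently
\begin{equation}\label{an.3}
u(x,y)\geq(1-\ep^2)Z(x)\quad\mbox{for $y$ between $0$ and $Y(x)$}.
\end{equation}
Again $u$ vanishes only at the origin, so $S_h$ shrinks to the origin as $h\to0$. Define
\[w(h)=\max\{|x|:Z(x)\leq h\},\qquad\ell_\pm(h)=\max_{S_h}(\pm y),\qquad\ell=\min(\ell_+,\ell_-).\]
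Then $\ell\geq h/\ep$, and $\ell(h)/h$ is nonincreasing by convexity.

\emph{Step 1. A shear.} Fix a small $h$. Everything above is symmetric in the two pieces, so we may assume
$\ell=\ell_-$. Choose $P=(x_P,\ell_+)\in S_h$ and put
\[\sigma=x_P/\ell_+,\qquad\xi=x-\sigma y.\]
By \eqref{an.2} and \eqref{an.3}, $(1-\ep^2)Z(x_P)\leq u(x_P,0)\leq h+\ep\ell_+\leq2\ep\ell_+$. Also
$Z(x)\geq h|x|/w$ for $|x|\geq w$. Whether or not $|x_P|\geq w$, we obtain
\begin{equation}\label{an.4}
|\sigma|\leq3\ep w/h.
\end{equation}
Let $R\in S_h$ have $y\leq0$. The segment $RP$ meets $\{y=0\}$ at a point of $S_h$, where $|\xi|=|x|\leq2w$ by
\eqref{an.3}. Since $\xi(P)=0$ and $\ell_-\leq\ell_+$, it follows that $|\xi(R)|\leq4w$. If instead $R\in S_h$ has
$0<y\leq Y(x)$, then $Z(x)\leq2h$ by \eqref{an.3}, so $|x|\leq2w$ and $y\leq2\ep h$. Therefore
\begin{equation}\label{an.5}
|\xi|\leq4w\ \mbox{ and }\ |y|\leq\ell\qquad\mbox{in }S_h\cap\{y\leq\max(0,Y(x))\}.
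\end{equation}

\emph{Step 2. The width of the section.} We claim that
\begin{equation}\label{an.6}
w^2\leq Ch^2/\ell.
\end{equation}
After a reflection in $x$ we may assume $Z(w)=h$. Let $x\in[0,w/2]$ and $\beta_-(x)\leq p\leq\beta_+(x)$. Then
$0\leq Z'(x)\leq2h/w$, and $q=q(x,p)$ satisfies $|q|\leq3h/w$. At $(x,Y(x))$ we have $|\xi|\leq w$ and
$|y|\leq\ell/2$. In the coordinates $(\xi,y)$, the supporting plane with slope $(q,p)$ has slope $(q,p+\sigma q)$.
This plane is at most $h$ at $P$ and at a point of $S_h$ with $y=-\ell$. Using \eqref{an.5} at the latter point, we
find
\[|p+\sigma q|\leq32h/\ell.\]
Now $p+\sigma q=(1-\sigma Y')p+\sigma Z'$, and $|\sigma Y'|\leq6\ep^2$ by \eqref{an.2} and \eqref{an.4}. Hence
$\beta_+-\beta_-\leq Ch/\ell$ on $[0,w/2]$. Integrating \eqref{an.1} over this interval gives
$w\leq C(h/\ell)(h/w)$, which is \eqref{an.6}.

\emph{Step 3. A barrier.} Estimate \eqref{an.6} holds for all small $h$. At a point of the seam in $S_h$ we apply it
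with $h'=Z(x)\leq h$. Since $h'/\ell(h')\leq h/\ell(h)$, we get $x^2\leq C(h/\ell)Z(x)$. Also
$(\sigma Y)^2\leq w^2Z^2/h^2\leq C(h/\ell)Z$. Write $S_h^-=S_h\cap\{y\leq Y(x)\}$. Together with \eqref{an.5}, we
have shown that for a constant $C_1$ independent of $h$,
\[\xi^2\leq C_1\frac{h}{\ell}Z\ \mbox{ on the seam in $S_h$},\qquad\xi^2\leq C_1\frac{h^2}{\ell}\ \mbox{ in $S_h^-$}.\]
Consider
\[v=\frac{\ell\,\xi^2}{4C_1h}+\frac{2\Lambda C_1h}{\ell}y^2-\frac{h}{4\ell}y,\qquad\det D^2v=2\Lambda.\]
For small $h$ we have $v\leq h/2+2\Lambda C_1h\ell\leq h$ in $S_h^-$, and $v\leq Z/4+|Y|\leq Z$ on the seam in
$S_h$. By the comparison principle, $v\leq u$ in $S_h^-$. Hence $u(0,y)\geq h|y|/(4\ell)$ for small $y<0$. This
contradicts $Du(0)=0$.
\end{proof}

Since $\sin\theta>0$ everywhere, \eqref{c1.4} shows that $T$ is absolutely continuous. Define $a_\pm$ by the
quotient in \eqref{int.4}. Then almost everywhere
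\begin{equation}\label{an.7}
\gamma''=k_\pm m_\pm-a_\pm N_\pm,\qquad a_\pm\geq0.
\end{equation}
By \eqref{c1.3}, for almost every $x$ and all $p$,
\begin{equation}\label{an.8}
A(x,p):=Z''(x)-pY''(x)=W(a_+\cos\vp+k_+\sin\vp),\qquad W=|\gamma_x|^2|n|.
\end{equation}
At this stage $a_\pm$ and $A(\cdot,p)$ are only known to be integrable.

\section{$C^2$ estimates}
\label{c2}

The lemmas of this section are stated for the piece $X(Q_+)$. By the reflection $y\mapsto-y$, they also hold with
the two pieces exchanged. In the theorems we label the pieces so that $k_+(0)\geq k_-(0)$. Then $k_+(0)>0$ and
$k_+(0)\geq|k_-(0)|$. Since $\theta$ stays away from $\pi$ near $0$, it follows from \eqref{int.3} that
$k_++k_-\cos\theta\geq c$ there. So with this labeling,
\begin{equation}\label{c2.1}
a_-\geq c>0\quad\mbox{near }0.
\end{equation}

\subsection{An obstacle problem}
Define
\[\psi(x,p)=\max_{Y(x)\leq y\leq y_0}\big[p(y-Y(x))-u(x,y)+Z(x)\big].\]
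This function is continuous and nonnegative. It is convex and nondecreasing in $p$, and it is positive exactly where
$p>\beta_+(x)$. Let $p_1=\beta_+(x_0)$. Comparing $u$ with its supporting plane of slope $(q(x_0,p_1),p_1)$ at
$(x_0,Y(x_0))$, we see that $\psi(\cdot,p_1)$ is at most $Z-p_1Y$ minus its tangent line at $x_0$. That is,
\begin{equation}\label{c2.2}
\psi(x,p_1)\leq\int_{x_0}^x(x-\tau)A(\tau,p_1)\,d\tau,\qquad p_1=\beta_+(x_0).
\end{equation}

By strict convexity, $u_y(0,y_0)>\beta_+(0)$. Fix $\bar p$ strictly between these two numbers. We only consider $x$
near $0$ and $p\leq\bar p$. Where $\psi>0$, the maximum is then attained at a single interior point, at which
$u_y=p$. So $u^*=\psi-Z+pY$ is the partial Legendre transform of $u$ there. It is smooth, with $u^*_{pp}=1/u_{yy}$
and $u^*_{xx}=-f/u_{yy}$. By \eqref{c1.1},
\begin{equation}\label{c2.3}
\psi_{xx}+\Lambda\psi_{pp}\geq A\quad\mbox{in }\{\psi>0\}
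\end{equation}
in the sense of distributions. The next lemma is a version of Caffarelli's nondegeneracy estimate for the obstacle
problem \cite{Ca3}. It requires a lower bound for $A$ only where $\psi>0$.

\begin{lemma}\label{c2lm.1}
Let $(x',p')$ be a point of
\[\cO=\{(x,p):x_1<x<x_2,\ \beta_+(x)<p<p_2\}.\]
Let $b\geq0$, and let $H\geq0$ be a function on $[x_1,x_2]$ with $H(x')=0$ and $H'$ absolutely continuous. Suppose
$A\geq H''+2\Lambda b$ almost everywhere in $\cO$. Then
\[\psi(x,p)>H(x)+b(p-p')^2\]
at some point of $\overline\cO$ with $x\in\{x_1,x_2\}$ or $p=p_2$. In particular, if $A\geq A_0>0$ in $\cO$ and
$x_2-x'=x'-x_1=r\leq p_2-p'$, then
\begin{equation}\label{c2.4}
\sup_\cO\psi\geq\frac{A_0r^2}{4\max(1,\Lambda)}.
\end{equation}
\end{lemma}

\begin{proof}
The set $\cO$ is open and bounded. By \eqref{c2.3}, the continuous function $\psi-H-b(p-p')^2$ is a subsolution of
$\partial_x^2+\Lambda\partial_p^2$ in $\cO$. It is positive at $(x',p')$, hence at some point of $\partial\cO$. At
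such a point $\psi>0$, so $p>\beta_+(x)$, and the point lies on one of the three stated sides. For \eqref{c2.4}, take
$H=A_0(x-x')^2/4$ and $b=A_0/(4\Lambda)$.
\end{proof}

\subsection{$C^2$ estimates for the seam}

\begin{lemma}\label{c2lm.2}
Let $p_*=\liminf_{x\to0}\beta_+(x)$. Suppose there are $c,\ep>0$ such that $a_+(x)\geq c$ whenever $x$ is near $0$
and $\beta_+(x)<p_*+\ep$. Then $\beta_+$ is continuous at $0$.
\end{lemma}

\begin{proof}
Otherwise $p_*<p_1:=\beta_+(0)$, by upper semicontinuity. Choose $x_j\to0$ and $p_j\to p_*$ with
$p_j>\beta_+(x_j)$. After passing to a subsequence and reflecting in $x$, we may assume $x_j>0$. We are free to
decrease $\ep$, and we take $\ep<p_1-p_*$. Given $\ep$, choose a small $\bar x>0$ such that $\beta_+\geq p_*-\ep$ on
$[0,\bar x]$, and let
\[\cO=\{0<x<\bar x,\ \beta_+(x)<p<p_*+\ep\}.\]
In $\cO$ we have $|\vp|\leq C\ep$ and $a_+\geq c$. So for small $\ep$, \eqref{an.8} gives $A\geq c_0(1+a_+)$ almost
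everywhere in $\cO$, with $c_0>0$ independent of $\ep$.

Put $F(x)=\int_0^x(x-\tau)(1+a_+(\tau))\,d\tau$. By \eqref{c2.2} and \eqref{an.8}, $\psi(x,p_1)\leq CF(x)$. Also
$\psi(x,p_*-\ep)=0$ on $[0,\bar x]$. Convexity in $p$ now yields
\begin{equation}\label{c2.5}
\psi\leq\frac{2\ep}{p_1-p_*}\,CF\leq\frac{c_0}{4}F\quad\mbox{in }\overline\cO,
\end{equation}
once $\ep$ is fixed small enough.

We apply Lemma \ref{c2lm.1} at $(x_j,p_j)$, with $b=c_0/(4\Lambda)$ and
\[H_j(x)=\frac{c_0}{2}\big[F(x)-F(x_j)-F'(x_j)(x-x_j)\big].\]
Note that $H_j\to c_0F/2$ uniformly. On the side $x=0$ we have $\psi=0$. For large $j$, \eqref{c2.5} gives
$\psi<H_j$ on the side $x=\bar x$, and $\psi\leq H_j+o(1)<H_j+b(p-p_j)^2$ on the side $p=p_*+\ep$. This contradicts
Lemma \ref{c2lm.1}.
\end{proof}

\begin{theorem}\label{c2th.1}
The normals $N_\pm$ are continuous along the seam. The seam is $C^2$, and both pieces are $C^1$ surfaces up to it.
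\end{theorem}

\begin{proof}
By \eqref{c2.1} and Lemma \ref{c2lm.2} for the piece $X(Q_-)$, the function $\beta_-$ is continuous at $0$. Suppose
that $p_*=\liminf_{x\to0}\beta_+(x)$ is less than $p_1=\beta_+(0)$. Put
\[\theta_*=\Phi(0,p_*)-\Phi(0,\beta_-(0))=\liminf_{x\to0}\theta(x),\qquad J(\vartheta)=k_-(0)+k_+(0)\cos\vartheta.\]
The function $J$ is strictly decreasing on $[0,\pi]$, and $a_+\sin\theta=J(\theta)+o(1)$ as $x\to0$. If
$J(\theta_*)>0$, then the hypothesis of Lemma \ref{c2lm.2} holds, and we have a contradiction.

So $J(\theta_*)\leq0$, and in particular $\theta_*>0$. Outside a null set we have $a_+\geq0$, and therefore
$J(\theta)\geq-o(1)$. Since also $\theta\geq\theta_*-o(1)$, it follows that $\theta\to\theta_*$, $\beta_+\to p_*$ and
$a_+\to0$ as $x\to0$ outside this null set. Then $\vp(x,p_1)$ tends to $\Phi(0,p_*)-\Phi(0,p_1)\in(-\pi,0)$. By
\eqref{an.8}, $A(x,p_1)\leq-c$ for almost every $x$ near $0$. This contradicts \eqref{c2.2}, because $\psi\geq0$.

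Thus $N_\pm$ are continuous at $s=0$, which was an arbitrary point. By \eqref{an.7}, $\gamma\in C^2$. Finally, let
$(x,y)\to(x_0,Y(x_0))$ with $y>Y(x)$. Every limit point of $Du(x,y)$ is a subgradient of $u$ at $(x_0,Y(x_0))$, and
$u_y(x,y)\geq\beta_+(x)\to\beta_+(x_0)$. So the only limit point is $(q(x_0,p),p)$ with $p=\beta_+(x_0)$. The same
argument applies to the other piece.
\end{proof}

From now on \eqref{an.7} and \eqref{an.8} hold at every point, and $\Phi$ is $C^1$.

\subsection{$C^{2,\alpha}$ estimates for the seam}

\begin{lemma}\label{c2lm.3}
The function $\beta_+$ is H\"older continuous near $0$ in each of the following cases:
\begin{enumerate}
\item[(i)] $a_+(0)>0$;
\item[(ii)] $a_-(0)>0$, and $\beta_-$ is H\"older continuous near $0$ with exponent $\alpha_0\in(0,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (i) put $\alpha_0=1$. For $x_0$ near $0$ and small $r$, let
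\[D(r)=\beta_+(x_0)-\min_{|x-x_0|\leq r}\beta_+(x).\]
We will find $\eta\in(0,1/2)$ and $L\geq1$, independent of $x_0$ and $r$, such that
\begin{equation}\label{c2.6}
D(r)\leq\max\{(1-\eta/2)D(2r),\,Lr^{\alpha_0}\}.
\end{equation}
Iteration then gives $\beta_+(x_0)-\beta_+(x)\leq C|x-x_0|^\alpha$ for some $\alpha>0$. Exchanging $x$ and $x_0$
proves the lemma.

To prove \eqref{c2.6} we may assume $D:=D(2r)\geq Lr^{\alpha_0}$. Put $p_1=\beta_+(x_0)$ and $p_0=p_1-D$. Put $A_1=1$
in case (i), and $A_1=a_+(x_0)+D$ in case (ii). We claim that for $|x-x_0|\leq2r$,
\begin{equation}\label{c2.7}
A(x,p_1)\leq CA_1,\qquad A(x,p)\geq cA_1\ \mbox{ if }\ \beta_+(x)<p<p_0+\eta D.
\end{equation}
Here $c$ and $C$ do not depend on $L$ and $\eta$, provided $L$ is large and $\eta$ is small.

In case (i) this is clear, since $A$ is continuous and $A(0,\beta_+(0))>0$. In case (ii) we use
\[\frac{\partial}{\partial\theta}\,\frac{k_-+k_+\cos\theta}{\sin\theta}=-\frac{k_++k_-\cos\theta}{\sin^2\theta},\]
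which is negative near $(0,\theta(0))$ because $a_-(0)>0$. By \eqref{c1.3} and the mean value theorem,
\begin{equation}\label{c2.8}
a_+(x)=a_+(x_0)+\omega\,(p_1-\beta_+(x))+O(r^{\alpha_0}),\qquad c\leq\omega\leq C.
\end{equation}
Since $a_+(x)\geq0$, this gives $\beta_+(x)-p_1\leq CA_1$. Hence $|\beta_+(x)-p_1|\leq CA_1$ and $a_+(x)\leq CA_1$. If
$\beta_+(x)\leq p_0+D/2$ and $L$ is large, \eqref{c2.8} also gives $a_+(x)\geq cA_1$. Both inequalities in
\eqref{c2.7} now follow from
\[A(x,p)=W(x,\beta_+(x))\,a_+(x)-(p-\beta_+(x))Y''(x).\]

By \eqref{c2.2} and \eqref{c2.7}, $\psi(x,p_1)\leq CA_1r^2$ for $|x-x_0|\leq2r$. For the same $x$ we have
$\psi(x,p_0)=0$. So by convexity in $p$,
\begin{equation}\label{c2.9}
\psi(x,p)\leq C\eta A_1r^2\quad\mbox{for }|x-x_0|\leq2r,\ p\leq p_0+\eta D.
\end{equation}
Suppose that \eqref{c2.6} fails. Then there is $x'$ with $|x'-x_0|\leq r$ and $\beta_+(x')<p':=p_0+\eta D/2$. Take
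$p_2=p_0+\eta D$. If $L\geq2/\eta$, then $r\leq p_2-p'$. So \eqref{c2.4}, \eqref{c2.7} and \eqref{c2.9} give
$cA_1r^2\leq C\eta A_1r^2$. This is impossible if we first choose $\eta$ small, and then $L$ large.
\end{proof}

\begin{theorem}\label{c2th.2}
Near $s=0$ we have $N_\pm\in C^\alpha$ and $\gamma\in C^{2,\alpha}$ for some $\alpha\in(0,1/2]$.
\end{theorem}

\begin{proof}
By \eqref{c2.1}, case (i) of Lemma \ref{c2lm.3} applies to $X(Q_-)$. Then case (ii) applies to $X(Q_+)$. So $N_\pm$,
$m_\pm$ and $\theta$ are H\"older continuous, and by \eqref{an.7} so is $\gamma''$.
\end{proof}

\subsection{$C^{2,\alpha}$ boundary estimates}
We need the planar case of Savin's localization theorem and pointwise estimate \cite[Sections 3 and 7]{Sa}.

\begin{savin}
Let $\Omega\subset\R^2$ be a convex domain with $B_\rho(\rho e_2)\subset\Omega\subset\{\zeta_2>0\}\cap B_{1/\rho}$.
Let $v\in C(\overline\Omega)$ be convex, with $\det D^2v=f$ and $0<\lambda\leq f\leq\Lambda$. Assume that $v\geq0$
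and $v(0)=0$, that $v\geq\ep\zeta_2$ fails for every $\ep>0$, and that
\[\rho|\zeta|^2\leq v(\zeta)\leq\rho^{-1}|\zeta|^2\quad\mbox{on }\partial\Omega\cap\{\zeta_2\leq\rho\}.\]
\begin{enumerate}
\item[(a)] Then $v(\zeta)\leq C|\zeta|^2\log^2|\zeta|$ for $|\zeta|\leq c$.
\item[(b)] Suppose also that $f$ is pointwise $C^\alpha$ at $0$, and that $\partial\Omega$ and $v|_{\partial\Omega}$
are pointwise $C^{2,\alpha}$ at $0$. Then $|v-P|\leq C|\zeta|^{2+\alpha}$ for $|\zeta|\leq c$, where $P$ is a convex
quadratic polynomial with $\det D^2P=f(0)$ and $|D^2P|\leq C$.
\end{enumerate}
The constants depend only on $\rho,\lambda,\Lambda$ and, in {\rm(b)}, on $\alpha$ and the pointwise norms of the data.
\end{savin}

\begin{lemma}\label{c2lm.4}
If $a_+(0)>0$, then near $\gamma(0)$ the piece $X(Q_+)$ is a $C^{2,\alpha}$ surface up to the seam.
\end{lemma}

\begin{proof}
The vectors $m_+(0)$ and $\gamma''(0)$ are independent and orthogonal to $T(0)$. For this proof we keep the $x$-axis,
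take the $y$-axis along their bisector, and orient the $z$-axis so that $N_+(0)$ has negative $z$-component. By
Theorem \ref{c2th.1}, the piece $X(Q_+)$ is still a $C^1$ graph $z=u(x,y)$ over $\{y\geq Y(x)\}$ near the origin. Now
$Y''(0)>0$. So $\Omega=\{Y(x)<y<\delta\}$ is a convex domain for small $\delta$, and $u$ is a convex solution of
\eqref{c1.1} in $\Omega$. By Theorem \ref{c2th.2}, $Y,Z\in C^{2,\alpha}$ and $\beta_+=u_y(x,Y(x))\in C^\alpha$.

Let $R_0=(x_0,Y(x_0))$ be near the origin, and let $v$ be $u$ minus its tangent plane at $R_0$. The function
$v(x,Y(x))$ vanishes to first order at $x_0$. Its second derivative is $Z''(x)-\beta_+(x_0)Y''(x)$, which lies in
$[c,C]$ because $a_+(0)>0$. So part (a) of Savin's theorem applies at $R_0$, with constants independent of $R_0$. It
gives $0\leq v(R)\leq C|R-R_0|^{3/2}$.

Let $R=(x,y)\in\Omega$ and $r=|R-R_0|$. For $e=(\pm1,1)$ and small $r$, we have $R+re\in\Omega$. So
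$D_ev(R)\leq Cr^{1/2}$ by convexity. Also $v_y(R)\geq\beta_+(x)-\beta_+(x_0)\geq-Cr^\alpha$. These three inequalities
give $|Dv(R)|\leq Cr^\alpha$. Since $K$ is a Lipschitz function of $(x,y)$ on $\overline\Omega$, the right hand side
$f$ of \eqref{c1.1} is pointwise $C^\alpha$ at $R_0$. Part (b) now gives a uniformly convex quadratic polynomial
$P$ with $|u-P|\leq C|R-R_0|^{2+\alpha}$, again uniformly in $R_0$.

Finally, let $R$ be an interior point near the origin, let $R_0$ be a nearest boundary point, and put $d=|R-R_0|$.
Subtract the tangent plane at $R_0$ and rescale $B_d(R)$ quadratically to the unit ball. The rescaled function
$\tilde u$ is within $Cd^\alpha$ of the rescaled polynomial $\tilde P$. Caffarelli's interior estimates
\cite{Ca1,Ca2} bound first a H\"older norm of $D\tilde u$ and then one of $D^2\tilde u$ on a smaller ball. Hence the
rescaled right hand side differs from $f(R_0)$ by at most $Cd^\alpha$ in $C^\alpha$ there, and $\tilde u$ is bounded
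in $C^{2,\alpha}$. The Schauder estimate for the linear equation satisfied by $\tilde u-\tilde P$ gives
$\|\tilde u-\tilde P\|_{C^{2,\alpha}}\leq Cd^\alpha$ on a ball of fixed radius. Thus $u$ is pointwise $C^{2,\alpha}$,
with a uniform constant, at all points of $\overline\Omega$ near the origin. This proves the lemma.
\end{proof}

\section{Smoothness up to the seam}
\label{sm}

It remains to exclude $a_+(0)=0$. For the Dirichlet problem with $C^3$ data on a uniformly convex domain, the
corresponding degeneracy is excluded by a cubic expansion; see \cite{CNS,Wa} and \cite[Section 3]{Sa}. Wang's
example \cite{Wa} shows that $C^{2,\alpha}$ data are not enough. We obtain the missing expansion from the other
piece.

\begin{theorem}\label{smth.1}
Both $a_+$ and $a_-$ are positive at every point of the seam.
\end{theorem}

\begin{proof}
We return to the coordinates of Section \ref{c1} and label the pieces so that \eqref{c2.1} holds. By Lemma
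\ref{c2lm.4} for $X(Q_-)$, the vectors $N_-$ and $m_-$ are $C^{1,\alpha}$ along the seam. Suppose $a_+(0)=0$. Then
$\gamma''(0)=k_+(0)m_+(0)$ with $k_+(0)>0$, so $Y''\geq c$ near $0$.

By \eqref{an.7}, $a_-^2=k_+^2-k_-^2+a_+^2$. In particular $k_+^2-k_-^2>0$ near $0$, and
\[\gamma''=k_-m_--\sqrt{k_+^2-k_-^2}\,N_-+O(a_+^2).\]
The first two terms on the right are $C^{1,\alpha}$. Let $p_1=\beta_+(0)$ and
\[B=Z-p_1Y=-\gamma\cdot n(0,p_1).\]
Then $B\geq0$, since $u\geq p_1y$. As a function of $s$, $B$ vanishes at $0$ together with its first two derivatives.
So for some constant $b_3$,
\begin{equation}\label{sm.1}
B_{ss}=b_3s+O(|s|^{1+\alpha})+O(a_+^2).
\end{equation}

Let $\rho(r)=\max_{|x|\leq r}a_+$. We claim that
\begin{equation}\label{sm.2}
\rho(r)\leq CE,\qquad\mbox{where }E=r+\rho(2r)^2.
\end{equation}
By \eqref{sm.1} and the chain rule, $|A(x,p_1)|=|B_{xx}|\leq CE$ for $|x|\leq2r$. By \eqref{c2.2}, it follows that
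$\psi(x,p)\leq CEr^2$ for $|x|\leq2r$ and $p\leq p_1$. Suppose $\beta_+(x')<p':=p_1-2LE$ for some $|x'|\leq r$, where
$L\geq1$ is a large constant. Put $p_2=p_1-LE$. For $|x|\leq2r$ and $p\leq p_2$ we have
\[A(x,p)=A(x,p_1)+(p_1-p)Y''(x)\geq cLE.\]
Since $r\leq p_2-p'$, \eqref{c2.4} gives $cLEr^2\leq CEr^2$, which is false for large $L$. Hence
$p_1-\beta_+\leq CE$ on $[-r,r]$. On this interval,
\[W(x,\beta_+)\,a_+=A(x,p_1)+(p_1-\beta_+)Y''\leq CE.\]
This proves \eqref{sm.2}.

By Theorem \ref{c2th.2}, $\rho(r)\leq Cr^\alpha$. Finitely many applications of \eqref{sm.2} improve this to
$\rho(r)\leq Cr$. Then \eqref{sm.1} gives $B=b_3s^3/6+O(|s|^{3+\alpha})$. Since $B\geq0$, we must have $b_3=0$.
Therefore
\begin{equation}\label{sm.3}
0\leq u-p_1y\leq Cr^{3+\alpha}
\end{equation}
on the arc $\{(x,Y(x)):|x|\leq r\}$, and by convexity on its convex hull.

Since $c\leq Y''\leq C$, this hull contains an ellipse $\{P\leq1\}\subset\{y>Y(x)\}$ with semiaxes $c_1r$ and
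$c_1r^2$. Here $P\geq0$ is the quadratic polynomial vanishing at the center, and $\det D^2P=4c_1^{-4}r^{-6}$. For a
small constant $c_2>0$, the function $v=Cr^{3+\alpha}+c_2r^3(P-1)$ satisfies $\det D^2v<\lambda$. By \eqref{c1.1},
$u-p_1y-v$ has no interior maximum in the ellipse. So $u-p_1y\leq v$ there. For small $r$, $v$ is negative at the
center. This contradicts \eqref{sm.3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inth.1}]
By Theorems \ref{anth.1} and \ref{smth.1}, only smoothness remains to be shown. By Theorem \ref{c2th.2} and Lemma
\ref{c2lm.4}, the following holds near the origin for $j=2$: the seam is $C^{j,\alpha}$, and $u$ is $C^{j,\alpha}$ up
to the seam from each side. Assume it holds for some $j\geq2$. Then $N_\pm$, $m_\pm$ and $\theta$ are
$C^{j-1,\alpha}$. So $\gamma\in C^{j+1,\alpha}$ by \eqref{int.4} and \eqref{an.7}.

On either side, let $\chi(x,y)=X^{-1}(x,y,u(x,y))$. This Lipschitz map is an isometry from the metric of the graph
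to $g$. If $\Gamma$ and $\tilde\Gamma$ are the Christoffel symbols of these two metrics, then off the seam
\[\partial_{il}\chi^a=\Gamma^m_{il}\,\partial_m\chi^a-\tilde\Gamma^a_{bc}(\chi)\,\partial_i\chi^b\,\partial_l\chi^c.\]
Here $\Gamma$ is $C^{j-2,\alpha}$ and $\tilde\Gamma$ is smooth, up to the seam. Hence $\chi\in C^{j,\alpha}$ up to the
seam, and the right hand side of \eqref{c1.1} is $C^{j-1,\alpha}$.

Equation \eqref{c1.1} is uniformly elliptic up to the seam, and both the boundary $y=Y(x)$ and the boundary values
$Z$ are $C^{j+1,\alpha}$. By boundary Schauder theory \cite[Section 11]{ADN}, $u$ is $C^{j+1,\alpha}$ up to the seam
from each side. By induction, $\gamma$, $u$ and $\chi$ are $C^\infty$ up to the seam. Since $\chi$ is an isometry,
its differential is invertible there. So $X$ is $C^\infty$ on $Q_+$ and on $Q_-$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inth.2}]
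Assume (i). By Alexandrov's gluing and existence theorems \cite{Al}, $M$ is isometric to the boundary of a convex
body or to a doubly covered planar convex domain. The latter is impossible because $K>0$. Now (F1) and Theorem
\ref{inth.1} give (ii). Uniqueness is Pogorelov's theorem that isometric closed convex surfaces are congruent
\cite[Ch.~III]{Po}.

Assume (ii). The normal curvatures $a_\pm$ of the seam are positive, since $K>0$ on the closed pieces. The two
decompositions $\gamma''=k_\pm m_\pm-a_\pm N_\pm$ and \eqref{c1.2} give the formula in \eqref{int.4}. Adding its two
cases, we obtain
\[k_++k_-=(a_++a_-)\tan\frac\theta2>0.\qedhere\]
\end{proof}

\end{document}
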